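\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbf{C}}
\newcommand{\iy}{\infty}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Esep}{E_D^{\mathrm{Sep}}}
\newcommand{\Eppt}{E_D^{\mathrm{PPT}}}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\ketbra}[2]{| #1 \rangle \langle #2 |}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Distilling random states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much entanglement and secret key can be distilled from many copies of a random state when two-way communication is unrestricted. For states on $\C^d\otimes\C^d$ induced by an environment of dimension $s\leq d$, we prove that the hashing rate $\log(d/s)$ cannot be exceeded by more than $2+(\log s)^2/\log d+o(1)$ ebits. For $d\leq s\leq d^2$, to leading order, at most one third of the mutual information can be distilled as entanglement and at most two fifths as key, whereas PPT operations distill one half. In particular, LOCC and PPT operations have different distillation rates. These results come from a new single-letter converse which applies to every bipartite state.
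\end{abstract}

\maketitle

\section*{Introduction}

Once a state is known to be entangled, one wants to know how much of its entanglement can be used. The standard measure is the distillable entanglement $E_D$: the number of ebits per copy that can be extracted by local operations and classical communication (LOCC) \cite{bdsw}. It is bounded below by the hashing rate \cite{dw}. The usual upper bounds are the squashed entanglement \cite{cw} and a family of quantities, such as the Rains bound \cite{rains}, which remain valid for the larger class of PPT operations.

We study $E_D$ for random induced states on $\C^d\otimes\C^d$ with an environment of dimension $s\leq d^2$. The detection of their entanglement by the partial transposition and by the realignment was analyzed by Aubrun \cite{aub} and by Aubrun and Nechita \cite{an}. For their distillable entanglement, the estimates of Hayden, Leung and Winter \cite{hlw} give
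\[ \log(d/s)-O(1)\leq E_D\leq \log(d/\sqrt s)+O(1). \]
There is evidence for the lower value when one restricts to a single copy or limits the communication \cite{hlw,my,lmy}. However, PPT operations attain the upper value. We prove that the lower value is correct within $2+o(1)$ ebits when $\log s=o(\sqrt{\log d})$, and within $o(\log s)$ when $s\to\iy$ and $s=d^{o(1)}$. There is no restriction on the number of copies or of rounds. When $s=d^\beta$ with $0<\beta<2$, we improve the upper value by a constant factor, both for $E_D$ and for the distillable key.

As an example, let three parties share a Haar-distributed pure state on $(\C^d)^{\otimes3}$. To leading order, two of them can distill at most $\frac13\log d$ ebits and $\frac25\log d$ secret bits per copy. Their PPT rate, their regularized relative entropy of entanglement and their squashed entanglement are all at least $\frac12\log d$. We are not aware of an earlier proof that the LOCC and PPT rates differ for some state. Such a gap is a weak form of the conjectured existence of bound entangled states with non-positive partial transpose, since PPT operations distill all non-PPT states \cite{evww}. We also give an explicit example, which determines the two-way quantum capacity of a Pauli channel to second order.

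The main tool is an upper bound on distillation rates obtained by permuting indices in $k$ copies of the state. Its proof uses H\"older's inequality with a Schatten exponent smaller than $1$, applied to each product Kraus operator separately. It expresses a trade-off: if every vector in the support of a state is very entangled, then noise is expensive to remove. A trade-off of this kind was found in \cite{hoss} for protocols which work by distinguishing the members of an ensemble. To handle tensor powers we use the linearization of integer Schatten norms from \cite{glr}. The resulting random matrix estimate is close in spirit to the Haagerup inequality for products of free groups used in \cite{cy}.

For unbalanced systems the loss of two ebits disappears, and we obtain $E_D$ up to $o(1)$. On the other hand, our upper and lower bounds do not match when $s$ is a fixed power of $d$, and we do not show that $E_D$ vanishes for any non-PPT state.

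Section \ref{sec:results} contains the definitions and the main statements. Section \ref{sec:wishart} states the random matrix estimate, which is applied to random states in Section \ref{sec:states}. The general converse is proved in Section \ref{sec:converse}. Section \ref{sec:tools} recalls some Gaussian tools, used in Section \ref{sec:proof-wishart} to prove the random matrix estimate. Section \ref{sec:comparison} makes the comparison with earlier bounds and treats the explicit example. Unbalanced systems are the subject of Section \ref{sec:unbalanced}.

\section{Background and main results}\label{sec:results}

\subsection{Distillation rates}

Logarithms are in base $2$, and $C$ denotes an absolute constant which may change from line to line. We write $\|\cdot\|_p$ for the Schatten (quasi-)norms, $0<p\leq\iy$. H\"older's inequality $\|AB\|_r\leq\|A\|_p\|B\|_q$, where $1/r=1/p+1/q$, holds in this whole range. We identify vectors of $\C^{d_1}\otimes\C^{d_2}$ with $d_1\times d_2$ matrices, so that $(a\otimes b)Y=aYb^{\mathsf T}$. The maximally entangled vector in $\C^r\otimes\C^r$ is then $\psi_r=\Id_r/\sqrt r$. The two parties are called $A$ and $B$, and $\Gamma$ is the partial transposition.

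Let $\rho$ be a state on $\C^{d_1}\otimes\C^{d_2}$. We denote by $E_D(\rho)$ the supremum of $\liminf\frac1n\log r_n$ over sequences of LOCC channels $\Psi_n$ such that $\langle\psi_{r_n},\Psi_n(\rho^{\otimes n})\psi_{r_n}\rangle\to1$. Allowing separable channels (those with Kraus operators $a_j\otimes b_j$) or PPT operations gives larger rates,
\[ E_D(\rho)\leq\Esep(\rho)\leq\Eppt(\rho). \]

A key distillation protocol produces a public transcript $j$ and private outputs $x,y\in\{1,\dots,r\}$. Given the transcript, the two parties act locally. The protocol is therefore described by positive operators $M_{j,x}$ and $N_{j,y}$ with $\sum_{j,x,y}M_{j,x}\otimes N_{j,y}=\Id$. If $\rho=TT^*$, the unnormalized state of an eavesdropper holding the purification is, up to transposition,
\[ \omega_{j,x,y}=T^*(M_{j,x}\otimes N_{j,y})T. \]
With $\omega_j=\sum_{x,y}\omega_{j,x,y}$, the \emph{error} of the protocol is
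\[ \sum_{j,x,y}\|\omega_{j,x,y}-\delta_{xy}\,\omega_j/r\|_1 . \]
The distillable key $K_D(\rho)$ is the supremum of the rates achievable from $\rho^{\otimes n}$ with vanishing error \cite{dw,hhho}. We use the following known facts, where $S$ is the von Neumann entropy.

\begin{enumerate}
\item The hashing inequality \cite{dw} states that $E_D(\rho)\geq S(\rho_B)-S(\rho)$.
\item Rains \cite{rains} showed that the best fidelity with $\psi_r$ under PPT operations is the maximum of $\tr(P\rho)$ over $0\leq P\leq\Id$ with $\|P^\Gamma\|_\iy\leq1/r$. Taking tensor powers, we get
\begin{equation}\label{eq:rains}
\Eppt(\rho)\geq-\log\|P^\Gamma\|_\iy\quad\text{if }0\leq P\leq\Id\text{ and }\tr(P\rho)=1.
\end{equation}
The logarithmic negativity, the Rains bound, the relative entropy of entanglement, the entanglement of formation and their regularizations are all at least $\Eppt$.
\item The squashed entanglement $\Esq(\rho)$ is the infimum of $\frac12I(A:B|R)$ over finite-dimensional extensions of $\rho$. One has $E_D\leq K_D\leq\Esq$ \cite{cw,cehhor}.
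\end{enumerate}

\subsection{A permutation bound}

For an integer $k\geq1$, let $\Xi$ be the unitary operator on $(\C^{d_1}\otimes\C^{d_2})^{\otimes k}$ which permutes the $k$ factors $\C^{d_1}$ cyclically and leaves the factors $\C^{d_2}$ in place. Define
\[ \Lambda_k(\rho)=(d_1d_2)^k\,\bigl\|\sqrt\rho^{\,\otimes k}\,\Xi\,\sqrt\rho^{\,\otimes k}\bigr\|_\iy . \]
The norm is unchanged if the operator is replaced by $(T^*)^{\otimes k}\,\Xi\,T^{\otimes k}$ for any factorization $\rho=TT^*$. The cyclic permutation of a composite system is the tensor product of the cyclic permutations of its parts, and it is a real matrix. Hence
\begin{equation}\label{eq:mult}
\Lambda_k(\rho\otimes\sigma)=\Lambda_k(\rho)\Lambda_k(\sigma),\qquad\Lambda_k(\bar\rho)=\Lambda_k(\rho).
\end{equation}

\begin{theorem}\label{thm:converse}
For every bipartite state $\rho$ and every integer $k\geq1$,
\[ \Esep(\rho)\leq\frac{\log\Lambda_k(\rho)}{k+1},\qquad K_D(\rho)\leq\frac{\log\Lambda_k(\rho)}{k+1/2}. \]
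\end{theorem}

For $k=1$, the first inequality is a weak form of the bound by half of the mutual information. For $k\geq2$ we will see that it fails for PPT operations.

\subsection{Random states}

Let $\mu_{N,s}$ be the law of the marginal on $\C^N$ of a uniformly distributed unit vector in $\C^N\otimes\C^s$. Below, $s=s(d)$ is any sequence in the indicated range, and \emph{typically} means with probability $1-o(1)$ as $d\to\iy$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\rho$ be a random state on $\C^d\otimes\C^d$ with law $\mu_{d^2,s}$.
\begin{enumerate}
\item If $1\leq s\leq d$, then typically
\[ \log\frac d{s+1}-o(1)\leq E_D(\rho)\leq\Esep(\rho)\leq\log\frac ds+2+\frac{(\log s)^2}{\log d}+o(1). \]
\item If $k\geq2$ is fixed and $d^{2/k}\leq s\leq d^2$, then typically
\begin{align*}
\Esep(\rho)&\leq\frac k{k+1}\log\frac d{\sqrt s}+3\log\log d,\\
K_D(\rho)&\leq\frac{2k}{2k+1}\log\frac d{\sqrt s}+3\log\log d.
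\end{align*}
\end{enumerate}
\end{theorem}

The mutual information of $\rho$ is typically $2\log(d/\sqrt s)+O(1)$ \cite{hlw}, so the case $k=2$ gives the fractions $1/3$ and $2/5$. The next proposition shows that the earlier bounds cannot give Theorem \ref{thm:main}. Its first part merely combines results of Rains and Montanaro.

\begin{proposition}\label{prop:old}
Let $\rho$ have law $\mu_{d^2,s}$.
\begin{enumerate}
\item If $(\log d)^2\leq s\leq d^2$, typically $\Eppt(\rho)\geq\log(d/\sqrt s)-C\log\log d$.
\item If $s\leq d$, typically $\Esq(\rho)\geq\log(d/\sqrt s)-C\log\log d$.
\end{enumerate}
\end{proposition}

The same phenomenon occurs without randomness. Recall that the two-way quantum capacity of a Pauli channel equals the distillable entanglement of its Choi state \cite{bdsw}.

\begin{theorem}\label{thm:pauli}
Let $\gamma_1,\dots,\gamma_{2m}$ be pairwise anticommuting Hermitian Pauli operators on $m$ qubits, and let $\rho_m$ be the Choi state of the channel $Z\mapsto\frac1{2m}\sum_i\gamma_iZ\gamma_i$. As $m\to\iy$,
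\[ E_D(\rho_m)=m-\log m+O(\log\log m), \]
while $\Eppt(\rho_m)$ and $\Esq(\rho_m)$ are at least $m-\frac12\log m-C$.
\end{theorem}

\section{Operator norm of twisted Wishart matrices}\label{sec:wishart}

Let $X$ be a $d_1d_2\times s$ matrix whose entries are independent standard complex Gaussian variables. We view its columns $X_1,\dots,X_s$ as $d_1\times d_2$ matrices. The \emph{twisted Wishart matrix} of order $k$ is the $s^k\times s^k$ matrix $W_k=(X^*)^{\otimes k}\,\Xi\,X^{\otimes k}$. With a suitable orientation of the cycle, its entries are
\begin{equation}\label{eq:entries}
(W_k)_{j_1\dots j_k,\,i_1\dots i_k}=\tr\bigl(X_{i_1}X_{j_1}^*X_{i_2}X_{j_2}^*\cdots X_{i_k}X_{j_k}^*\bigr).
\end{equation}
For $k=1$ this is an ordinary Wishart matrix. We prove the following estimate in Section \ref{sec:proof-wishart}.

\begin{theorem}\label{thm:wishart}
Suppose that $2\leq d_1\leq d_2$ and $d_2/d_1\leq s\leq d_1d_2$. For every $k\geq1$,
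\[ \E\|W_k\|_\iy\leq d_1\bigl(\sqrt{d_1}+\sqrt{d_2}\bigr)^{2k}+(Ck^3\log d_2)^k\,(d_1d_2s)^{k/2}. \]
\end{theorem}

The first term comes from noncrossing partitions and does not depend on $s$. It is important that $k$ may grow with the dimensions.

\section{From twisted Wishart matrices to distillation: proof of Theorem \ref{thm:main}}\label{sec:states}

We keep general dimensions as in Theorem \ref{thm:wishart}, for use in Section \ref{sec:unbalanced}. Set $\kappa=d_1s/d_2$ and let $d_1\to\iy$. The state $\rho=XX^*/\|X\|_2^2$ has law $\mu_{d_1d_2,s}$, and
\[ \Lambda_k(\rho)=\bigl(d_1d_2/\|X\|_2^2\bigr)^k\,\|W_k\|_\iy. \]
By Chebyshev's inequality, typically $\|X\|_2^2\geq(1-d_1^{-1/2})d_1d_2s$. By Markov's inequality, typically $\|W_k\|_\iy\leq(\log d_1)\E\|W_k\|_\iy$. Thus, for any choice of $k$ as a function of the dimensions, typically
\begin{multline}\label{eq:master}
\log\Lambda_k(\rho)\leq k\log\frac{d_2}s+\log\log d_1+O\bigl(k/\sqrt{d_1}\bigr)\\
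+\log\Bigl[d_1\bigl(1+\sqrt{d_1/d_2}\bigr)^{2k}+\bigl(Ck^3\sqrt\kappa\log d_2\bigr)^k\Bigr].
\end{multline}

\begin{proposition}\label{prop:two-sided}
Suppose that $d_1\leq d_2\leq d_1^{O(1)}$ and $1\leq\kappa\leq d_1$. Then typically
\begin{align*}
E_D(\rho)&\geq\log\frac{d_2}s-\log\Bigl(1+\frac1\kappa\Bigr)-o(1),\\
\Esep(\rho)&\leq\log\frac{d_2}s+2\log\Bigl(1+\sqrt{\frac{d_1}{d_2}}\Bigr)+\frac{(\log\kappa)^2}{\log d_1}+o(1).
\end{align*}
\end{proposition}

\begin{proof}
Choose
\[ k=\left\lfloor\frac{\log d_1}{\frac12\log\kappa+5\log\log d_1}\right\rfloor. \]
For large $d_1$ we have $1\leq k\leq\log d_1$ and $Ck^3\log d_2\leq(\log d_1)^5$. The second term in the square bracket of \eqref{eq:master} is then at most $d_1$, hence at most the first. Since $\log d_1=\log(d_2/s)+\log\kappa$, Theorem \ref{thm:converse} gives
\[ \Esep(\rho)\leq\log\frac{d_2}s+2\log\Bigl(1+\sqrt{\frac{d_1}{d_2}}\Bigr)+\frac{\log\kappa+\log\log d_1+1}{k+1}+o(1). \]
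By the choice of $k$ and the arithmetic-geometric mean inequality, the last fraction is at most $\bigl((\log\kappa)^2+C(\log\log d_1)^2\bigr)/\log d_1$. This proves the upper bound.

For the lower bound we use the hashing inequality, together with $S(\rho)\leq\log s$ and $S(\rho_B)\geq-\log\tr\rho_B^2$. The marginal $\rho_B$ has law $\mu_{d_2,d_1s}$, so its mean purity is
\[ \E\tr\rho_B^2=\frac{d_2+d_1s}{d_1d_2s+1}\leq\frac{1+1/\kappa}{d_2}. \]
The quantity $(\tr\rho_B^2)^{1/4}$ is a Schatten $4$-norm of the underlying unit vector, and is therefore $1$-Lipschitz. By L\'evy's lemma its fluctuations are of order at most $(d_1d_2s)^{-1/2}=o(d_2^{-1/4})$. Hence typically $\tr\rho_B^2\leq(1+o(1))(1+1/\kappa)/d_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $d_1=d_2=d$, so that $\kappa=s$. Part (1) is Proposition \ref{prop:two-sided}. In part (2) we have $d\leq s^{k/2}$, so for large $d$ the square bracket in \eqref{eq:master} is at most $(\log d)^{2k}s^{k/2}$. Typically, therefore,
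\[ \log\Lambda_k(\rho)\leq k\log(d/\sqrt s)+(2k+2)\log\log d, \]
and both inequalities follow from Theorem \ref{thm:converse}.
\end{proof}

\section{Proof of Theorem \ref{thm:converse}}\label{sec:converse}

For a state $\rho=TT^*$ on $\C^{d_1}\otimes\C^{d_2}$, put
\[ \nu_k(\rho)=d_1d_2\max_{|v|\leq1}\|Tv\|_{2k}^2, \]
where $Tv$ is viewed as a matrix. This does not depend on the choice of $T$. For every $d_1\times d_2$ matrix $Y$ we have $\|Y\|_{2k}^{2k}=\langle Y^{\otimes k},\Xi\,Y^{\otimes k}\rangle$, so
\begin{equation}\label{eq:nu}
\nu_k(\rho)\leq\Lambda_k(\rho)^{1/k}.
\end{equation}
Throughout this section $q=2k/(2k+1)<1$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|aYb\|_q\leq\|a\|_2\,\|Y\|_{2k}\,\|b\|_2.
\end{equation}

\subsection{Entanglement}

\begin{proposition}\label{prop:ebits}
If $\Psi$ is a separable channel and $F=\langle\psi_r,\Psi(\rho)\psi_r\rangle$, then $rF\leq\nu_k(\rho)^{k/(k+1)}$.
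\end{proposition}

\begin{proof}
Let $a_j\otimes b_j$ be Kraus operators of $\Psi$, so that $F=\sum_j|T^*(a_j\otimes b_j)^*\psi_r|^2$. Choose a unit vector $v_j$ parallel to $T^*(a_j\otimes b_j)^*\psi_r$, and set $Y_j=a_j(Tv_j)b_j^{\mathsf T}$. Then
\[ rF=\sum_j|\tr Y_j|^2\leq\sum_j\|Y_j\|_1^2. \]
We have two estimates on these matrices. First,
\[ \sum_j\|Y_j\|_2^2\leq\sum_j\|(a_j\otimes b_j)T\|_2^2=\tr\Psi(\rho)=1. \]
Second, taking the trace in $\sum_ja_j^*a_j\otimes b_j^*b_j=\Id$ gives $\sum_j\|a_j\|_2^2\|b_j\|_2^2=d_1d_2$. By \eqref{eq:holder},
\[ \sum_j\|Y_j\|_q^2\leq\nu_k(\rho). \]
The number $\theta=k/(k+1)$ satisfies $1=\theta/q+(1-\theta)/2$. Hence $\|Y_j\|_1\leq\|Y_j\|_q^\theta\|Y_j\|_2^{1-\theta}$, and H\"older's inequality for the sum over $j$ yields $\sum_j\|Y_j\|_1^2\leq\nu_k(\rho)^\theta$.
\end{proof}

Apply the proposition to $\rho^{\otimes n}$. By \eqref{eq:nu} and \eqref{eq:mult} we get $rF\leq\Lambda_k(\rho)^{n/(k+1)}$, which proves the first inequality of Theorem \ref{thm:converse}. It also shows that the fidelity decays exponentially at any higher rate.

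\subsection{Secret key}

At the end of a key distillation protocol the eavesdropper's state may be mixed, so a single vector $v_j$ no longer suffices. We replace it by a projection $Q$, and we replace $Tv_j$ by the realignment of $TQT^*$. Recall that the realignment of an operator $H$ on $\C^{d_1}\otimes\C^{d_2}$ is the $d_1^2\times d_2^2$ matrix with entries $(H^R)_{aa',bb'}=H_{ab,a'b'}$. If $T_i$ denote the columns of $T$, then
\[ (TQT^*)^R=\sum_{i,i'}Q_{ii'}\,T_i\otimes\overline{T_{i'}}. \]
This is the image under $T\otimes\bar T$ of a vector of norm $\|Q\|_2$. Applying \eqref{eq:nu} and \eqref{eq:mult} to $\rho\otimes\bar\rho$, we obtain
\begin{equation}\label{eq:realigned}
\|(TQT^*)^R\|_{2k}\leq\frac{\Lambda_k(\rho)^{1/k}}{d_1d_2}\,\|Q\|_2.
\end{equation}

\begin{proposition}\label{prop:key}
Let $L=1+\lfloor\log\max(d_1,d_2)\rfloor$. If a key with $r$ values can be distilled from $\rho$ with error at most $1/10$, then $r\leq CL^3\Lambda_k(\rho)^{2/(2k+1)}$.
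\end{proposition}

\begin{proof}
Write $M_j=\sum_xM_{j,x}$ and $N_j=\sum_yN_{j,y}$, and set
\[ p_j=\tr\omega_j,\qquad w_j=\frac{\tr M_j\tr N_j}{d_1d_2},\qquad\e_j=\sum_x\|\omega_{j,x,x}-\omega_j/r\|_1. \]
Then $\sum p_j=\sum w_j=1$ and $\sum\e_j\leq1/10$. We fix a transcript with $p_j>0$ and omit the index $j$.

Let $G$ be the set of values $x$ such that
\begin{gather*}
\tr M_x\leq\frac{20\tr M}r,\qquad\tr N_x\leq\frac{20\tr N}r,\\
\sum_y\tr\omega_{x,y}\leq\frac{20p}r,\qquad\sum_y\tr\omega_{y,x}\leq\frac{20p}r.
\end{gather*}
Each condition excludes at most $r/20$ values. Thus $|G|\geq4r/5$ and
\begin{equation}\label{eq:good}
\sum_{x\in G}\tr\omega_{x,x}\geq\tfrac45p-\e.
\end{equation}

List the eigenvalues of $M_x$ in decreasing order. Decompose $M_x=\sum_{l=0}^{L-1}M_x^l$, where $M_x^l$ retains the eigenvalues with positions in $[2^l,2^{l+1})$. Then $M_x^l$ has rank at most $2^l$, and $\|M_x^l\|_2\leq2^{-l/2}\tr M_x$. Decompose $N_y=\sum_mN_y^m$ in the same way, and let
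\[ \omega_{x,y}^{l,m}=T^*(M_x^l\otimes N_y^m)T. \]
This operator is positive and has rank at most $2^{l+m}$. Put $\lambda_t=2^{-t}p/(5L^2)$, and let $Q_t$ be the spectral projection of $\omega$ on $(\lambda_t,\iy)$. Its rank is at most $5L^22^t$. We consider the matrices
\[ Y^{l,m}=\bigl(\tr Q_{l+m}\,\omega_{x,y}^{l,m}\bigr)_{x,y\in G}, \]
and estimate their traces from both sides.

For the lower estimate, fix $x$. Let $\Pi_x$ be the projection onto the sum, over $l$ and $m$, of the ranges of $(\Id-Q_{l+m})\omega_{x,x}^{l,m}$. Apply the Gram--Schmidt procedure to these ranges in decreasing order of $l+m$. The kernels of the $Q_t$ are nested, so the pair $(l,m)$ contributes at most $2^{l+m}$ vectors, all in $\ker Q_{l+m}$. Hence $\tr\Pi_x\omega\leq\sum_{l,m}2^{l+m}\lambda_{l+m}=p/5$. It follows that
\[ \sum_{l,m}\tr(\Id-Q_{l+m})\,\omega_{x,x}^{l,m}\leq\tr\Pi_x\omega_{x,x}\leq\frac p{5r}+\|\omega_{x,x}-\omega/r\|_1. \]
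Summing over $x\in G$ and using \eqref{eq:good}, we get
\begin{equation}\label{eq:lower}
\sum_{l,m}\tr Y^{l,m}\geq\tfrac35p-2\e.
\end{equation}

For the upper estimate, note that $Y=Y^{l,m}$ has nonnegative entries, with row and column sums at most $20p/r$. Therefore $\|Y\|_\iy\leq20p/r$. Moreover $Y_{xy}=\tr\bigl(TQ_{l+m}T^*(M_x^l\otimes N_y^m)\bigr)$, which means that
\[ Y=a\,(TQ_{l+m}T^*)^R\,b. \]
Here row $x$ of $a$ lists the entries of $(M_x^l)^{\mathsf T}$, and column $y$ of $b$ lists those of $(N_y^m)^{\mathsf T}$. By the definition of $G$,
\[ \|a\|_2\leq20\cdot2^{-l/2}\,\frac{\tr M}{\sqrt r},\qquad\|b\|_2\leq20\cdot2^{-m/2}\,\frac{\tr N}{\sqrt r}. \]
Now \eqref{eq:holder} and \eqref{eq:realigned} give $\|Y\|_q\leq CLw\Lambda_k(\rho)^{1/k}/r$, as the powers of $2$ cancel. Consequently
\[ \tr Y\leq\|Y\|_q^q\,\|Y\|_\iy^{1-q}\leq\frac{CL}r\,\Lambda_k(\rho)^{q/k}\,w^qp^{1-q}. \]

We sum this over $l$, $m$ and the transcripts. Since $\sum_jw_j^qp_j^{1-q}\leq1$, comparison with \eqref{eq:lower} gives $2/5\leq CL^3\Lambda_k(\rho)^{q/k}/r$.
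\end{proof}

For $\rho^{\otimes n}$ we have $L=O(n)$, so the factor $L^3$ does not affect the rate. By \eqref{eq:mult}, this proves the second inequality of Theorem \ref{thm:converse}.

\section{Background on Wick products and Khintchine inequalities}\label{sec:tools}

We write $\#\alpha$ for the number of cycles of $\alpha\in S_k$, and $\xi$ for a full cycle. The sum $\#\alpha+\#(\alpha^{-1}\xi)$ is either equal to $k+1$ or at most $k-1$. The permutations of the first kind correspond to noncrossing partitions. Those with $b$ cycles are counted by the Narayana number $\frac1k\binom kb\binom k{b-1}$, which is at most $\binom kb^2$; see \cite{nsp}.

We need two properties of Wick products \cite[Chapters 3 and 4]{janson}. First, if $g_1,\dots,g_n$ are centered and jointly Gaussian, then
\begin{equation}\label{eq:wick}
g_1\cdots g_n=\sum_\pi\ \prod_{\{a,b\}\in\pi}\E[g_ag_b]\ \ \wick{\prod_{c\text{ unpaired}}g_c}\,,
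\end{equation}
where $\pi$ runs over all partial pairings of $\{1,\dots,n\}$. Second, write $X=h^{-1/2}(X^{(1)}+\dots+X^{(h)})$ with independent copies $X^{(t)}$. If $\ell_1,\dots,\ell_h$ are entries or conjugates of entries, then
\begin{equation}\label{eq:decoupling}
\wick{\ell_1(X)\cdots\ell_h(X)}\;=h^{h/2}\,\E\bigl[\ell_1(X^{(1)})\cdots\ell_h(X^{(h)})\bigm|X\bigr].
\end{equation}
By Jensen's inequality, when bounding an expected norm we may therefore replace a Wick product of degree $h$ by a product of independent copies, at the cost of a factor $h^{h/2}$.

Let $(A_{u_1\dots u_h})$ be a finite family of matrices of the same size. For $J\subset\{1,\dots,h\}$, the \emph{flattening} $A_{[J]}$ is the block matrix with blocks $A_{u_1\dots u_h}$, whose block rows are indexed by $(u_t)_{t\in J}$ and whose block columns are indexed by $(u_t)_{t\notin J}$. The next lemma is the noncommutative Khintchine inequality, applied $h$ times with Schatten exponent $2\lceil\log D\rceil$; see \cite{hp} and \cite[Section 9.8]{pisier-os}.

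\begin{lemma}\label{lem:nck}
Let $g^{(1)},\dots,g^{(h)}$ be independent standard complex Gaussian vectors. If every flattening has at most $D$ rows, where $D\geq2$, then
\[ \E\Bigl\|\sum_{u_1,\dots,u_h}g^{(1)}_{u_1}\cdots g^{(h)}_{u_h}A_{u_1\dots u_h}\Bigr\|_\iy\leq(C\log D)^{h/2}\max_J\|A_{[J]}\|_\iy. \]
\end{lemma}

In our applications the coefficients are products of Kronecker deltas, and the norms of the flattenings can be read from a diagram. Each Gaussian factor is a \emph{box} with three legs, of dimensions $d_1$, $d_2$ and $s$. Each delta is a \emph{wire}, whose ends are legs of boxes, row indices or column indices. A flattening puts each box on the row side or on the column side, and it is a tensor product over the wires. A wire of dimension $w$ joining the two sides is an identity matrix and contributes $1$ to the norm. A wire with both ends on the same side is a vector and contributes $\sqrt w$.

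\section{Proof of Theorem \ref{thm:wishart}}\label{sec:proof-wishart}

We expand \eqref{eq:entries} using \eqref{eq:wick}. A pair contributes only if it joins a letter $X$ to a letter $X^*$, so there are at most $(k+1)^k$ terms.

The complete pairings are indexed by $\alpha\in S_k$. The term associated with $\alpha$ is a permutation operator on $(\C^s)^{\otimes k}$ multiplied by $d_2^{\#\alpha}d_1^{\#(\alpha^{-1}\xi)}$. The sum of these terms has norm at most
\[ d_1\sum_{b=1}^k\binom kb^2d_2^bd_1^{k-b}+k!\,d_2^{k-1}\leq d_1\bigl(\sqrt{d_1}+\sqrt{d_2}\bigr)^{2k}+k!\,(d_1d_2s)^{k/2}. \]
We used the hypothesis $s\geq d_2/d_1$ in the form $d_2\leq(d_1d_2s)^{1/2}$.

Consider now a pairing with $m<k$ pairs, and set $l=k-m$. The pairs can be removed one at a time by the rules
\begin{align*}
\E\tr(X_iUX_j^*V)&=\delta_{ij}\tr U\tr V,\\
\E\tr(X_iU)\tr(X_j^*V)&=\delta_{ij}\tr(UV).
\end{align*}
This leaves $m$ wires from row indices to column indices, and a product of at most $m+1$ traces of words in which $X$ and $X^*$ alternate. At least one word is not empty. The empty words therefore give a scalar factor of at most $d_2^m$.

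We decouple the $2l$ remaining letters by \eqref{eq:decoupling}, and obtain a diagram with $l$ boxes $X$ and $l$ boxes $\bar X$. The wires of dimension $d_1$ form a perfect matching between the two kinds of boxes, and so do the wires of dimension $d_2$. The wire of dimension $s$ leads to a column index for a box $X$, and to a row index for a box $\bar X$.

Fix a flattening. Call a box \emph{aligned} if it lies on the same side as the other end of its wire of dimension $s$, and let $l+t$ be the number of aligned boxes. The wires of dimension $s$ contribute $s^{(l+t)/2}$. A wire between two boxes has both ends on the same side exactly when one box is aligned and the other is not. Each of the two matchings contains at most $l-|t|$ such wires. Since $s\leq d_1d_2$, the flattening has norm at most
\[ d_2^m\,s^{(l+t)/2}(d_1d_2)^{(l-|t|)/2}\leq d_2^m(d_1d_2s)^{l/2}\leq(d_1d_2s)^{k/2}. \]

Each flattening has at most $s^k(d_1d_2s)^{2k}\leq d_2^{10k}$ rows. By Lemma \ref{lem:nck}, the term associated with our pairing has expected norm at most
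\[ (2k)^k\,(Ck\log d_2)^k\,(d_1d_2s)^{k/2}. \]
Summing over the pairings completes the proof. \qed

\section{Comparison with earlier bounds}\label{sec:comparison}

We begin with a lower bound on the squashed entanglement which depends only on the support of the state.

\begin{lemma}\label{lem:squashed}
Let $V:\C^s\to\C^d\otimes\C^d$ be an isometry. Suppose that each of the channels $Z\mapsto\tr_BVZV^*$ and $Z\mapsto\tr_AVZV^*$ can be written as
\[ \Phi(Z)=\tr(HZ)\,\frac{\Id}d+\Phi_0(Z),\qquad\|H\|_\iy\leq\eta,\quad\|\Phi_0\|_{2\to2}\leq\frac\eta{\sqrt d}. \]
Then every state $\rho$ supported in the range of $V$ satisfies
\[ \Esq(\rho)\geq\log(d/\sqrt s)-2\log(2\eta). \]
\end{lemma}

\begin{proof}
We use Pisier's vector-valued Schatten spaces \cite{pisier-lp}, in the conventions of \cite{djkr}. The completely bounded norms $\|\cdot\|_{cb,p\to p'}$ obey complex interpolation. They agree with the ordinary norms for maps of rank one, and for all maps when $p=p'=2$. A channel has $\|\cdot\|_{cb,1\to1}=1$, and the identity map on $s\times s$ matrices has $\|\cdot\|_{cb,1\to\iy}=s$. Finally, the norm of a state $\omega_{RE}$ in $S_1[S_p]$ is $2^{-(1-1/p)H_p(E|R)}$, where the conditional R\'enyi entropy $H_p(E|R)$ tends to $S(E|R)$ as $p\to1$.

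Interpolating between $1\to\iy$ and $3/2\to3/2$ shows that the identity map has $\|\cdot\|_{cb,4/3\to2}\leq s^{1/4}$. Also $\|H\|_4\leq\eta s^{1/4}$. Hence
\[ \|\Phi\|_{cb,4/3\to2}\leq c:=2\eta s^{1/4}/\sqrt d. \]
A second interpolation, with $1\to1$, gives $\|\Phi\|_{cb,p\to p'}\leq c^\theta$ for $1/p=1-\theta/4$ and $1/p'=1-\theta/2$.

Every extension $\rho_{ABR}$ is the image under $V$ of a state $\omega_{RE}$ with $E=\C^s$. Apply the last inequality to $\omega$, take logarithms, divide by $\theta$ and let $\theta\to0$. We obtain
\[ S(A|R)\geq\tfrac12S(AB|R)-2\log c, \]
and the same bound holds for $S(B|R)$. Adding the two gives $I(A:B|R)\geq-4\log c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:old}]
Let $P$ be the projection onto the support of $\rho$, which is a uniformly random subspace of dimension $s$. Montanaro \cite{mon} proved that $\E\|P^\Gamma\|_\iy\leq C\sqrt s/d$ whenever $\min(s,d)\geq2(\log\max(s,d))^{3/2}$. Part (1) follows from Markov's inequality and \eqref{eq:rains}.

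For part (2), take $V=XW_1^{-1/2}$, where $W_1=X^*X$. Since $s\leq d$, the standard bound on the smallest singular value of a Gaussian matrix shows that typically $\|W_1^{-1}\|_\iy\leq2/d^2$. With $Z'=W_1^{-1/2}ZW_1^{-1/2}$, we have
\[ \tr_BVZV^*=\sum_{i,j}Z'_{ij}X_iX_j^*=\tr(d^2W_1^{-1}Z)\,\frac\Id d+\sum_{i,j}Z'_{ij}\,\wick{X_iX_j^*}\,. \]
The matrix which sends $Z'$ to the last sum is a centered realigned Wishart matrix, of the kind introduced in \cite{an}. Its diagram has two boxes joined by a wire of dimension $d$. Each box also has a wire of dimension $d$ to the rows and a wire of dimension $s$ to the columns. The flattenings have norms $d^{3/2}$, $s\sqrt d$ or $\sqrt{ds}$. By \eqref{eq:decoupling} and Lemma \ref{lem:nck}, its expected norm is at most $Cd^{3/2}\log d$. The same holds for the other partial trace. Thus Lemma \ref{lem:squashed} typically applies with $\eta=(\log d)^2$.
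\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pauli}]
Put $d=2^m$ and $s=2m$. Then $\rho_m=TT^*$, where $T$ has columns $\gamma_i/\sqrt{ds}$. The hashing inequality gives $E_D(\rho_m)\geq m-\log s$.

For $I=(i_1,\dots,i_n)$, let $\gamma_I=\gamma_{i_1}\otimes\dots\otimes\gamma_{i_n}$ and $\epsilon_I=\epsilon^{(1)}_{i_1}\cdots\epsilon^{(n)}_{i_n}$, where the $\epsilon_i^{(t)}$ are independent uniform signs. A product of the $\gamma_i$ has zero trace unless each of them occurs an even number of times. For a unit vector $v$, expanding the trace and applying Bonami's hypercontractive inequality gives
\[ d^{-n}\Bigl\|\sum_Iv_I\gamma_I\Bigr\|_{2k}^{2k}\leq\E\Bigl(\sum_I|v_I|\epsilon_I\Bigr)^{2k}\leq(2k-1)^{nk}. \]
Hence $\nu_k(\rho_m^{\otimes n})\leq\bigl((2k-1)d^{1+1/k}/s\bigr)^n$. By Proposition \ref{prop:ebits},
\[ \Esep(\rho_m)\leq m-\log s+\frac{\log s}{k+1}+\log(2k). \]
The choice $k=\lceil\log s\rceil$ proves the formula for $E_D$.

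We turn to PPT operations. For $J\subset\{1,\dots,s\}$, let $u_J$ be the product of the $\gamma_j$, $j\in J$, in increasing order. The vectors $u_J/\sqrt d$ are orthonormal. With $t=s^{-1/2}$, the operator
\[ P=\frac1d\sum_{|J|\text{ odd}}t^{|J|-1}\ketbra{u_J}{u_J} \]
satisfies $0\leq P\leq\Id$ and $\tr(P\rho_m)=1$. We have $(\ketbra uu)^\Gamma=(u\otimes u^*)\mathsf F$, where $\mathsf F$ is the flip, and $u_J^*=(-1)^{(|J|-1)/2}u_J$ for odd $|J|$. The operators $z_j=\gamma_j\otimes\gamma_j$ are commuting Hermitian involutions, and
\[ P^\Gamma=\frac1{2\mathrm itd}\Bigl(\prod_j(\Id+\mathrm itz_j)-\prod_j(\Id-\mathrm itz_j)\Bigr)\mathsf F. \]
Thus $\|P^\Gamma\|_\iy\leq(1+t^2)^{s/2}/(td)\leq\sqrt{es}/d$, and \eqref{eq:rains} gives the bound on $\Eppt$.

Finally, for the isometry $V=\sqrt s\,T$,
\[ \tr_BVZV^*=\tr(Z)\,\frac\Id d+\frac1d\sum_{i<j}(Z_{ij}-Z_{ji})\gamma_i\gamma_j. \]
The other partial trace is given by the same formula with $\gamma_i^{\mathsf T}$ in place of $\gamma_i$. Lemma \ref{lem:squashed} applies with $\eta=\sqrt2$ and gives the bound on $\Esq$.
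\end{proof}

\section{Distilling states in an unbalanced tensor product}\label{sec:unbalanced}

The two ebits in Theorem \ref{thm:main} come from the spread of the singular values of a square Gaussian matrix: the largest is about twice their quadratic mean. When $d_2\gg d_1$, the singular values are nearly equal and this loss disappears.

\begin{theorem}\label{thm:unbalanced}
Let $\rho$ be a random state on $\C^{d_1}\otimes\C^{d_2}$ with law $\mu_{d_1d_2,s}$, and let $\kappa=d_1s/d_2$. Suppose that, as $d_1\to\iy$,
\[ d_2\leq d_1^{O(1)},\qquad d_2/d_1\to\iy,\qquad\kappa\to\iy,\qquad\log\kappa=o\bigl(\sqrt{\log d_1}\bigr). \]
Then $E_D(\rho)-\log(d_2/s)$ and $\Esep(\rho)-\log(d_2/s)$ tend to $0$ in probability.
\end{theorem}

\begin{proof}
Under these assumptions every error term in Proposition \ref{prop:two-sided} tends to $0$, and $E_D\leq\Esep$.
\end{proof}

The lower bound is achieved by hashing, which uses one-way communication. For these states, neither two-way communication nor general separable operations improve on it by more than $o(1)$ ebits per copy.

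\end{document}
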